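\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[width=5.7in,height=8.5in,centering]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Gal}{\operatorname{Gal}}
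\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vtx}[1]{\langle #1\rangle}
\renewcommand{\pmod}[1]{~(\textup{mod}~#1)}

\title{The obstructions to curvatures in $K$-Apollonian packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stange decomposed the Schmidt arrangement of an imaginary quadratic field $K\neq\QQ(\sqrt{-3})$ into $K$-Apollonian packings, and conjectured a local-to-global principle for their curvatures. We determine the congruence obstructions for every $K$, confirming the predicted modulus, and we show that the local-to-global principle fails for every $K$ in which $2$ ramifies. The failures come from an explicit list of reciprocity obstructions, and we prove that the list is complete: for $K\neq\QQ(i)$, a family $\{ux^d\}$ of any degree contains infinitely many curvatures unless these obstructions exclude all of its members. For even $d$, all but $O(X/(\log X)^R)$ of the unexcluded $x\le X$ give curvatures, for every $R$. In particular, there are no reciprocity obstructions when $2$ is unramified.
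\end{abstract}

\maketitle

\section{Introduction}

Let $K\neq\QQ(\sqrt{-3})$ be an imaginary quadratic field, of discriminant $\Delta$. The images of $\widehat\RR$ under $\PSL_2(\OK)$ make up the \emph{Schmidt arrangement} of $K$. Stange \cite{Stange} proved that these circles, taken with both orientations, are partitioned into \emph{$K$-Apollonian packings}, each governed by a thin group. For $K=\QQ(i)$ they are the primitive integral Apollonian packings, up to scaling. All curvatures lie in $\sqrt{-\Delta}\,\ZZ$. We divide by $\sqrt{-\Delta}$ throughout, so that \emph{curvature} means what is called reduced curvature in \cite{Stange}.

Call an integer \emph{admissible} for a packing $\Pcal$ if it is congruent to a curvature of $\Pcal$ to every modulus. Conjecture 1.4 of \cite{Stange} makes two predictions. The first is that admissibility is decided modulo an explicit divisor of $24$ depending on $\Delta$. The second, the local-to-global principle, is that only finitely many positive admissible integers fail to be curvatures.

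For $\QQ(i)$, the congruence conditions were found by Fuchs \cite{Fuchs}, and Bourgain and Kontorovich \cite{BK} showed that almost all admissible integers occur. Fuchs, Stange and Zhang \cite{FSZ} extended the latter result to every $K$, with $O(X^{1-\eta})$ exceptions up to $X$ for some $\eta>0$, and gave a procedure for finding a modulus for a given group. Haag, Kertzer, Rickards and Stange \cite{HKRS} then disproved the local-to-global principle for $\QQ(i)$. They found \emph{reciprocity obstructions}: families $\{ux^d\}$, in their case with $d=2$ or $4$, which contain infinitely many admissible integers and no curvatures. (We will allow $x$ to be confined to an arithmetic progression in this definition.) Shi, Shi, Whitehead, Williams-Tracy and Zhang \cite{Shi} found the congruence conditions and quadratic obstructions for four further kinds of packing, of which the cubic packing is the case $K=\QQ(\sqrt{-2})$. Rickards and Stange \cite{RS} did the same for packings attached to $\QQ(\sqrt{-3})$. In these papers the absence of other obstructions is supported by computation; the problem of ruling them out is noted in the introduction of \cite{Shi}.

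In this paper we treat all $K$ at once, and we prove the absence of obstructions as well as their presence. When $\Delta$ is even we write $\Delta=-4D$.

\begin{theorem}\label{thm:cong}
Let $\Pcal$ be a $K$-Apollonian packing. If $\Delta$ is even, then $\Pcal$ has a \emph{type} $t$, one of those listed for $D$ in Table \ref{table}. If $3$ is inert in $K$, then $\Pcal$ has a further invariant $r=\pm1$. An integer $n$ is admissible if and only if both of the following hold:
\begin{enumerate}
\item if $\Delta$ is even, then $n$ lies in one of the residue classes listed for $(D,t)$;
\item if $3$ is inert, then $n\equiv 0$ or $r\pmod 3$.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
\caption{The types for $\Delta=-4D$, and the function $\theta$.}\label{table}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|l|c|l|l|}
\hline
$D$ & $t$ & residues of $n$ & $\theta(n)$\\
\hline
$1\pmod 8$ & $1$ & $0,1,4\pmod 8$ & $1$\\
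 & $5$ & $0,4,5\pmod 8$ & $(-1)^{v_2(n)}$\\
 & $3$ & $2,3\pmod 4$ & $1$ if $n\equiv2,7\pmod 8$, otherwise $-1$\\
\hline
$5\pmod 8$ & $1$ & $0,1\pmod 4$ & $1$ if $v_2(n)$ is even, otherwise $0$\\
 & $3$ & $2,3\pmod 4$ & none\\
\hline
$2\pmod 4$ & $1$ & $0,1,2\pmod 4$ & $-1$ if $n\equiv D+4\pmod 8$, otherwise $1$\\
 & $3$ & $0,2,3\pmod 4$ & none\\
\hline
\end{tabular}
\end{table}

This proves the first prediction, with the modulus conjectured in \cite{Stange}. It also shows that the experimental Tables 1 and 2 of that paper omit nothing. (Two of the sets listed there for $\Delta\equiv12\pmod{32}$ are the negatives of those above, and do not occur.)

A type, or a packing of that type, is \emph{signed} if Table \ref{table} gives it a function $\theta$. All other packings, including all those with $\Delta$ odd, are \emph{unsigned}. In Section \ref{sec:hilbert} we attach to each signed packing an invariant $\kappa=\pm1$, which can be computed from any one circle. Put $\Delta^*=3\Delta$ if $3$ is inert. Otherwise put $\Delta^*=\Delta$ and $r=1$.

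\begin{definition}
A positive admissible integer $n$ is \emph{obstructed} if $\Pcal$ is signed, the squarefree part of $n$ divides $\Delta^*$, and
\[
\theta(n)\,r^{v_3(n)}=-\kappa .
\]
The other positive admissible integers are \emph{eligible}.
\end{definition}

\begin{theorem}\label{thm:obs}
No obstructed integer is a curvature of $\Pcal$. For each $K$, every combination of values of those invariants $t,r,\kappa$ that apply is attained by some packing. In particular, whenever $\Delta$ is even there is a $K$-Apollonian packing for which every square is admissible and no positive square is a curvature.
\end{theorem}

So the second prediction is false for every even $\Delta$. For $\Delta=-4$ and $-8$ these are the quadratic obstructions of \cite{HKRS} and \cite{Shi}. The failure can occur even in the fundamental packing (the one containing $\widehat\RR$), which has $t=r=\kappa=1$. For example, the fundamental packing of $\QQ(\sqrt{-6})$ misses $2x^2$ for all odd $x$.

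Our main result is a converse. The families in question have $O(X^{1/2})$ members up to $X$, so the bound of \cite{FSZ} says nothing about them.

\begin{theorem}\label{thm:main}
Let $\Pcal$ be a $K$-Apollonian packing, and let $u,d,R$ be positive integers with $d$ even. If $K=\QQ(i)$, assume $4\nmid d$. Then, for $X\ge2$,
\[
\#\{1\le x\le X:\ ux^d\text{ is eligible and is not a curvature of }\Pcal\}\ll_{\Pcal,u,d,R}\frac{X}{(\log X)^R}.
\]
\end{theorem}

The restriction for $\QQ(i)$ is necessary, because of the quartic obstructions of \cite{HKRS}. For the other fields we obtain a classification of the reciprocity obstructions of all degrees, odd or even.

\begin{corollary}\label{cor:complete}
Suppose $K\neq\QQ(i)$. Let $u,d\ge1$ be integers and let $I$ be an infinite arithmetic progression of positive integers. The set $\{ux^d:x\in I\}$ contains infinitely many curvatures of $\Pcal$ if it contains an eligible integer, and none otherwise. In particular, some $K$-Apollonian packing has a reciprocity obstruction if and only if $2$ ramifies in $K$.
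\end{corollary}

These results suggest the following correction to Stange's conjecture.

\begin{conjecture}\label{conj}
All but finitely many eligible integers are curvatures of $\Pcal$.
\end{conjecture}

We do not prove Conjecture \ref{conj} for any packing. For odd $\Delta$ it coincides with the original local-to-global conjecture, which therefore remains open in that case.

We briefly describe the proofs. The curvatures of the neighbours of a circle are the primitive values of a shifted binary form, as Sarnak \cite{Sarnak} observed for $\QQ(i)$; see \cite{Stange,FSZ} for general $K$. Following the idea of \cite{HKRS}, we track a quadratic symbol $\chi$ of this form from circle to circle. Across a tangency it changes by a $2$-adic Hilbert symbol, and this reduces Theorems \ref{thm:cong} and \ref{thm:obs} to the study of $p$-adic versions of the tangency graph (Sections \ref{sec:graphs}--\ref{sec:obs}). Theorem \ref{thm:main} takes two steps. In Section \ref{sec:seed}, strong approximation on quadrics supplies one circle of curvature $uj^2$. In Section \ref{sec:two} we show that $um^2$ occurs at distance two from that circle whenever a certain norm equation in a biquadratic field has a suitable solution. The right side of the equation splits into factors linear in $m$, so it is everywhere locally soluble under a fixed congruence condition on $m$. What remains is a class group obstruction. As in Bernays' theorem on binary forms \cite{Bernays}, this disappears when there are enough prime factors, which a sieve provides in Section \ref{sec:powers}.

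\section{Notations}

Let $\epsilon\in\{0,1\}$ have the parity of $\Delta$ and put $\tau=(\epsilon+\sqrt\Delta)/2$, so that $\OK=\ZZ[\tau]$. We write $N$ for the norm of $K/\QQ$ and
\[
[\beta,\delta]=(\overline\beta\delta-\beta\overline\delta)/\sqrt\Delta,
\]
which is the determinant of $\beta,\delta$ in the basis $1,\tau$. Put $\Ocal_p=\OK\otimes\ZZ_p$ and $U_p=N(\Ocal_p^\times)$. Then $U_p=\ZZ_p^\times$ for $p\nmid\Delta$, and $U_p$ is the group of unit squares for odd $p\mid\Delta$. If $\Delta=-4D$, then $N(x+y\tau)=x^2+Dy^2$, and $U_2$ consists of the classes $1,5\pmod8$ for odd $D$, and $1,1+D\pmod 8$ for even $D$.

We write $(x,y)_p$ for the Hilbert symbol \cite[Chapter III]{Serre}. It equals $1$ if $x+y$ is a square, and it equals $(x+y,-xy)_p$ if $x+y\ne0$. For $2$-adic units $x,y$, we have $(x,y)_2=-1$ exactly when $x\equiv y\equiv3\pmod4$, and $(2,x)_2=-1$ exactly when $x\equiv\pm3\pmod 8$.

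\section{Preliminaries}

We use the following facts from \cite[Section 3, Definition 4.3, and Propositions 4.6, 4.9, 4.10]{Stange}. The oriented circles of the Schmidt arrangement are the circles $M(\widehat\RR)$, where $M$ is a matrix over $\OK$ of determinant $\pm1$. The circle determines $M$ up to unit scalars and right multiplication by $\SL_2(\ZZ)$. If $M$ has lower row $(\beta,\delta)$, the curvature is $[\beta,\delta]$. The circles immediately tangent to it, which we call its \emph{neighbours}, are
\[
MgV(\widehat\RR),\qquad g\in\SL_2(\ZZ),\qquad V=\begin{pmatrix}1&\tau\\0&-1\end{pmatrix}.
\]
The $K$-Apollonian packings are the connected components of the resulting graph. The circles of a packing have disjoint interiors, so at most one of them has negative curvature.

\begin{definition}
A \emph{row} over $\ZZ$ (or $\ZZ_p$) is a pair $(\beta,\delta)$ generating the unit ideal of $\OK$ (or $\Ocal_p$). Its \emph{curvature} is $b=[\beta,\delta]$, and its \emph{form} is
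\[
f(x,y)=N(x\beta+y\delta)=Ax^2+Bxy+Cy^2 .
\]
Its \emph{swap} is the row $(\beta,\delta)V=(\beta,\tau\beta-\delta)$.
\end{definition}

The form $f$ is primitive. Indeed, if $p$ divided the norms of $\beta$, $\delta$ and $\beta+\delta$, then two of these elements would lie in the same prime above $p$. From $\overline\beta\delta=(B+b\sqrt\Delta)/2$ we get
\begin{equation}\label{eq:disc}
B^2-4AC=\Delta b^2 .
\end{equation}
The data of the swap, which we always mark with primes, are
\begin{equation}\label{eq:swap}
b'=A-b,\quad A'=A,\quad B'=\epsilon A-B,\quad C'=C+N(\tau)A-\tfrac12(\epsilon B-\Delta b).
\end{equation}
In particular, the neighbours of a circle have curvatures $f(x,y)-b$ with $\gcd(x,y)=1$.

\section{The $p$-adic tangency graphs}\label{sec:graphs}

\begin{definition}
The vertices of the graph $\Gcal_p$ are the pairs $(b,f)$ arising from rows over $\ZZ_p$, with $f$ taken up to $\SL_2(\ZZ_p)$-equivalence. An edge, possibly a loop, joins the vertex of each row to the vertex of its swap. We write $\Gcal_2^*$ for the subgraph of $\Gcal_2$ on the vertices with $b\neq0$.
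\end{definition}

A packing maps into a single component of each $\Gcal_p$. For $b\in\ZZ_p$ and $a=N(\lambda)\in U_p$, let $\vtx{b,a}$ be the vertex of the row $(\lambda,b\tau/\overline\lambda)$. It has curvature $b$ and form $a^{-1}N(ax+b\tau y)$.

\begin{lemma}\label{lem:moves}\leavevmode
\begin{enumerate}[(i)]
\item A vertex $(b,f)$ equals $\vtx{b,a}$ for every unit $a$ represented by $f$.
\item We have $\vtx{b,a}=\vtx{b,a_1}$ if and only if $a_1/a=N(x+b\tau y)$ for some $x,y\in\ZZ_p$. This holds if $a_1/a$ is a square. It always holds if $b$ is a unit, and we then write $\vtx b$.
\item The vertex $\vtx{b,a}$ is adjacent to $\vtx{a-b,a}$. For units $x,y$, there is a walk
\begin{equation}\label{eq:walk}
\vtx{b,a},\quad\vtx{ax^2-b,a},\quad\vtx{b+a(y^2-x^2),a}.
\end{equation}
\item If $b$ is a unit, $\beta\in\Ocal_p\smallsetminus p\Ocal_p$ and $p\mid N(\beta)$, then $\vtx b$ is adjacent to $\vtx{N(\beta)-b}$.
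\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use $\SL_2(\ZZ_p)$ to arrange $N(\beta)=a$, and then subtract a $\ZZ_p$-multiple of $\beta$ from $\delta$ to arrange $\overline\beta\delta=b\tau$. Part (ii) follows from (i), and (iii) follows from (i), (ii) and \eqref{eq:swap}. For (iv), complete $\beta$ to a basis $\beta,\delta$ of $\Ocal_p$ with $[\beta,\delta]=b$, and swap.
\end{proof}

\begin{proposition}\label{prop:odd}
Let $p$ be odd. The graph $\Gcal_p$ is connected unless $p=3$ is inert. In that case it has two components, indexed by $r=\pm1$; the component $r$ consists of the $\vtx b$ with $b\equiv r$ and the $\vtx{b,a}$ with $b\equiv0$, $a\equiv r\pmod 3$. In all cases every component contains a loop.
\end{proposition}

\begin{proof}
The walk \eqref{eq:walk} changes $b$ by any element of $p\ZZ_p$. For $p\geq5$ it can also add the unit $3a$, so every vertex is connected to $\vtx1$. For $p=3$, every vertex with $3\mid b$ is adjacent to $\vtx{a-b}$, so every vertex is connected to $\vtx1$ or $\vtx{-1}$. If $3$ is not inert, Lemma \ref{lem:moves}(iv) connects these two.

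Suppose $3$ is inert. We check that no edge changes the index $r$ described in the statement. If $A=b+b'$ is a unit, then either $b\equiv b'\not\equiv0$, or one curvature is divisible by $3$ and both ends have index $A$ modulo $3$. If $3\mid A$, then $\beta\in3\Ocal_3$, so $3$ divides $b$ and $b'$, and $C\equiv C'$ are units.

Finally, there is a loop at $\vtx{a/2}$ for every $a\in U_p$.
\end{proof}

Now suppose $\Delta=-4D$. Then \eqref{eq:disc} and \eqref{eq:swap} give
\begin{equation}\label{eq:even}
AC=(B/2)^2+Db^2,\qquad C-Db=C'-Db'.
\end{equation}
The \emph{type} $t$ of a vertex $\vtx{b,a}$ of $\Gcal_2$ is the residue of $b$ if $b$ is odd, and of $a-b$ if $b$ is even. It is taken modulo $4$, except that we take it modulo $8$ when $D\equiv1\pmod8$ and $t\equiv1\pmod 4$.

To see that this is well defined, let $b$ be even. By Lemma \ref{lem:moves}(ii) the vertex determines $a$ modulo $4$. If $t\equiv1\pmod4$, then $4\mid Db$, because $a\equiv1\pmod 4$ when $D$ is odd. In that case the vertex determines $a$ modulo $8$. From the description of $U_2$, the curvatures of the vertices of type $t$ fill exactly the residue classes of Table \ref{table}.

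\begin{proposition}\label{prop:two}
If $\Delta$ is odd, then $\Gcal_2^*$ is connected. If $\Delta$ is even, then adjacent vertices of $\Gcal_2$ have the same type, and any two vertices of $\Gcal_2^*$ of the same type are connected in $\Gcal_2^*$.
\end{proposition}

\begin{proof}
For even $\Delta$ there are three kinds of edge.
\begin{enumerate}[(a)]
\item One curvature is even, say $b$, and $b'$ is odd. The ends are $\vtx{b,A}$ and $\vtx{b'}$, and both have type $b'$.
\item Both are odd. Then $A$ is even and $C$ is odd. By \eqref{eq:even}, $b+b'=A\equiv2\pmod4$, and $b+b'\equiv 2\pmod 8$ if $D\equiv1\pmod 8$. So the types agree.
\item Both are even. Then $C,C'$ are odd and $4\mid A$, so $b\equiv b'\pmod4$. The types agree because $(C'-b')-(C-b)=(D-1)(b'-b)$.
\end{enumerate}

For any $\Delta$, the walk \eqref{eq:walk}, with $ax^2\neq b$, connects $\vtx{b,a}$ to $\vtx{b_1,a}$ in $\Gcal_2^*$ whenever $b\equiv b_1\pmod8$ and $bb_1\neq0$. Each vertex of even curvature is adjacent to one of odd curvature. It therefore remains to connect the appropriate odd classes modulo $8$.

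If $\Delta$ is odd, the form $N(x+2\tau y)=(x+y)^2-\Delta y^2$ represents all units. So $\vtx{2,a}$ and $\vtx{6,a}$ are independent of $a$, and each is adjacent to every vertex of odd curvature. If $\Delta=-4D$ with $D$ odd, then $x^2+4Dy^2$ represents all of $U_2$, and in the same way $\vtx{2,1}$ is adjacent to every $\vtx b$ with $b\equiv3\pmod4$. If $D\equiv5\pmod 8$, Lemma \ref{lem:moves}(iv) with $\beta=1+\tau$ joins $\vtx1$ to $\vtx D$. If $D$ is even, the same lemma with $\beta=\tau$ and $\beta=2+\tau$ gives the walk $\vtx b,\vtx{D-b},\vtx{b+4}$.
\end{proof}

These two propositions define the invariants $r$ and $t$ of a packing.

\section{Hilbert symbols along tangencies}\label{sec:hilbert}

Let $\Ccal$ be a circle of curvature $b\ne0$. For odd $p$, let $\vtx{b,a}$ be its image in $\Gcal_p$, and set
\[
\chi_p(\Ccal)=(a,b)_p=\Big(\frac ap\Big)^{v_p(b)},\qquad \chi(\Ccal)=\prod_{p\text{ odd}}\chi_p(\Ccal).
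\]
This is independent of the choice of $a$, by Lemma \ref{lem:moves}(ii).

\begin{lemma}\label{lem:recip}
If $\Ccal,\Ccal'$ are neighbours with nonzero curvatures $b,b'$, then
\[
\chi(\Ccal)\chi(\Ccal')=(b,b')_2 .
\]
\end{lemma}

\begin{proof}
Take rows related by a swap. Since $b+b'=A\ge0$, we have $(b,b')_\infty=1$. By the product formula, it is enough to show that $\chi_p(\Ccal)\chi_p(\Ccal')=(b,b')_p$ for odd $p$.

If $p\nmid A$, then $(b,b')_p=(A,-bb')_p=(A,b)_p(A,b')_p$, as required. If $p\mid A$ and $p\nmid b$, all three symbols are $1$. If $p$ divides $A$ and $b$, it divides $B$, and $C\equiv C'\pmod p$ are units. By \eqref{eq:disc},
\[
(4C+\Delta b)b+4Cb'=B^2 .
\]
Hence $(Cb,Cb')_p=1$, which says that $(b,b')_p=(C,b)_p(C',b')_p$.
\end{proof}

Give each edge of $\Gcal_2^*$ the \emph{sign} $(b,b')_2$. The sign $\sgn(w)$ of a walk $w$ is the product of the signs of its edges.

\begin{proposition}\label{prop:signs}
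Consider a component of $\Gcal_2^*$.
\begin{enumerate}[(i)]
\item If $\Delta$ is odd or the type is unsigned, the component has a closed walk of sign $-1$.
\item If the type is signed, there is a function $\vartheta$ on its vertices, with values $\pm1$, such that each edge $vv'$ has sign $\vartheta(v)\vartheta(v')$. On the vertices of curvature $n$, the function $\vartheta$ equals $\theta(n)$ if $\theta(n)\neq0$, and takes both values if $\theta(n)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
All symbols in this proof are $2$-adic.

(i) For odd $\Delta$, the proof of Proposition \ref{prop:two} gives a closed walk with curvatures $1,2,3,6,1$. Its sign is $(3,12)=-1$. In the other cases $t=3$, and one of $\beta=1+\tau$, $\tau$, $2+\tau$ has $N(\beta)\equiv6\pmod8$. For $b=N(\beta)/2$, Lemma \ref{lem:moves}(iv) gives a loop at $\vtx b$, of sign $(b,b)=-1$.

(ii) We go through the edges of kinds (a), (b), (c) from the proof of Proposition \ref{prop:two}. For an edge of kind (c), put $e=C-Db=C'-Db'$, which is a unit. Then $eb+Cb'=(B/2)^2$ by \eqref{eq:even}, so $(eb,Cb')=1$, that is,
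\begin{equation}\label{eq:ee}
(b,b')=(e,C)(C,b)(e,b').
\end{equation}

Suppose first that $t\equiv1\pmod 4$. Put $\vartheta\vtx b=1$ for odd $b$, and $\vartheta\vtx{b,a}=(a,-b)$ for even $b$. Odd curvatures are $1$ modulo $4$. So in case (a) we have $(b,b')=(A,-bb')=(A,-b)$, and in case (b) we have $(b,b')=1$. In case (c), $4$ divides $Db$ and $Db'$, so $(e,C)=(-1,C)$ and $eC'\equiv1+Db'\pmod8$. By \eqref{eq:ee}, we must show that
\[
(eC',b')=(C',-1).
\]
If $4\mid b'$, then $C'\equiv1\pmod4$, and either $eC'$ is a square, or $eC'\equiv5\pmod 8$ and $v_2(b')=2$. Both sides are then $1$. If $b'\equiv2\pmod4$, then $D$ is even, $C'\equiv3\pmod4$ and $eC'\equiv5\pmod8$. Both sides are then $-1$.

We compare this $\vartheta$ with the table at even $n$. If $D$ is odd, $(a,-n)$ is $1$ for $a\equiv1$ and $(-1)^{v_2(n)}$ for $a\equiv5\pmod 8$. When $v_2(n)$ is odd we have $8\mid n$. Then $a\equiv t\pmod8$ if $D\equiv1\pmod8$, whereas both classes of $a$ occur if $D\equiv5\pmod 8$. If $D$ is even and $4\mid n$, then $a$ is a square. If $D$ is even and $n\equiv2\pmod4$, then $a\equiv1+D\pmod 8$. Since $(1+D,-D)=1$, we get $(a,-n)=(1+D,n/D)$, which is $1$ exactly when $n\equiv D\pmod8$.

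The remaining signed type is $t=3$ with $D\equiv1\pmod8$. Here odd curvatures are $3$ and even curvatures are $2$ modulo $4$. Put $\vartheta=(2,b)$ for odd $b$ and $\vartheta=(-1,b)$ for even $b$; this is $\theta(b)$. In case (a), $(b,b')=(2,b')(b/2,b')=(2,b')(-1,b)$. In case (b), $b$ and $b'$ are $3$ and $7$ modulo $8$ in some order, so $(b,b')=-1=(2,b)(2,b')$. In case (c), $C\equiv1$ and $e\equiv3\pmod4$, so \eqref{eq:ee} reads $(b,b')=(2,eC)(-1,b')$. Finally $eC\equiv1-b\pmod8$, so $(2,eC)=(-1,b)$.
\end{proof}

\begin{proposition}\label{prop:kappa}
In a signed packing, $\kappa=\chi(\Ccal)\vartheta(\Ccal)$ has the same value for all circles $\Ccal$ of nonzero curvature.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:recip} and Proposition \ref{prop:signs}, the value agrees on neighbours of nonzero curvature. Assign the value $1$ to a circle of curvature $0$. Its form is primitive, non-negative and of discriminant $0$, so it is the square of an integral linear form. Thus the type is $1$ and all its neighbours have square curvature. Those of nonzero curvature have $\chi=\vartheta=1$. So the value agrees across every edge of the packing.
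\end{proof}

\section{Congruence and reciprocity obstructions}\label{sec:obs}

Fix a circle $\Ccal_0\in\Pcal$ of nonzero curvature.

\begin{lemma}\label{lem:lift}
Let $n\neq0$ be an integer and $S$ a finite set of primes containing $2$. For each odd $p\in S$, let $\vtx{n,a_p}$ be a vertex in the component of $\Ccal_0$ in $\Gcal_p$. Let $w$ be a walk in $\Gcal_2^*$ from the vertex of $\Ccal_0$ to a vertex of curvature $n$. Then there are circles $\Ccal\in\Pcal$ with curvature arbitrarily close to $n$ in $\prod_{p\in S}\ZZ_p$, such that
\[
\chi(\Ccal)=\sgn(w)\chi(\Ccal_0),\qquad \chi_p(\Ccal)=(a_p,n)_p\quad\text{for odd }p\in S.
\]
\end{lemma}

\begin{proof}
For odd $p$ the component contains a loop, so there are walks from $\Ccal_0$ to $\vtx{n,a_p}$ of every large length. We may lengthen $w$ without changing its sign by going back and forth along an edge. So we may take all the walks to have one length $l$.

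Formula \eqref{eq:swap} depends only on $(b,f)$. The walk at $p$ is therefore obtained from a fixed row of $\Ccal_0$ by multiplying successively by $g_{1,p}V,\dots,g_{l,p}V$, for some $g_{i,p}\in\SL_2(\ZZ_p)$. Choose $g_i\in\SL_2(\ZZ)$ close to $g_{i,p}$ for all $p\in S$. This gives a walk in $\Pcal$ whose curvatures and forms are close to those of the local walks. In particular its curvatures are nonzero. Hilbert symbols are locally constant, and Lemma \ref{lem:recip} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cong}]
The conditions are necessary by Propositions \ref{prop:odd} and \ref{prop:two}. Suppose that $n$ satisfies them, and let $q$ be a modulus. Changing $n$ modulo $24q$, we may assume $n\neq0$. The same propositions supply the data for Lemma \ref{lem:lift}, with $S$ the set of primes dividing $2q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
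Suppose the squarefree part of $n>0$ divides $\Delta^*$, and that $\vtx{n,a_p}$ lies in the component of $\Pcal$ for each odd $p\mid n$. At ramified $p$ the unit $a_p$ is a square, and $a_3\equiv r\pmod3$ if $3$ is inert and divides $n$. Hence
\begin{equation}\label{eq:forced}
\prod_{p\mid n,\ p\text{ odd}}(a_p,n)_p=r^{v_3(n)} .
\end{equation}
If $\Pcal$ is signed, $\theta(n)\neq0$ and $n$ is a curvature, then Propositions \ref{prop:signs} and \ref{prop:kappa} give $\kappa=\theta(n)r^{v_3(n)}$. So $n$ is not obstructed.

To attain given invariants, choose a prime $\ell\nmid6\Delta$ with $\ell\equiv r\pmod3$, and with $\ell\equiv t\pmod8$ if $\Delta$ is even. The norm is surjective modulo $\ell$, so we can choose $\beta=x+y\tau$ with $\gcd(x,y)=1$ such that $\big(\frac{N(\beta)}\ell\big)$ has either prescribed sign. Take $\delta\in\OK$ with $[\beta,\delta]=1$. The ideal $(\beta,\ell\delta)$ contains $\ell$ and $N(\beta)$, so this pair is the lower row of a matrix in $\SL_2(\OK)$. The corresponding circle has curvature $\ell$, invariants $t$ and $r$, and the prescribed value of $\chi$. In the signed case $\kappa=\theta(\ell)\chi$ can thus be either sign. The last assertion is the case $(t,r,\kappa)=(1,1,-1)$.
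\end{proof}

\section{One curvature in a square class}\label{sec:seed}

This section proves the following.

\begin{proposition}\label{prop:seed}
If $n$ is eligible, then $nj^2$ is a curvature of $\Pcal$ for some integer $j$ with $j^2\equiv1\pmod{120}$.
\end{proposition}

We need integral points on quadrics subject to coprimality conditions. These are provided by the following form of strong approximation, in which $\mathbb A_f$ denotes the finite adeles of $\QQ$.

\begin{theorem}[Cao and Huang {\cite[Theorem 1.6]{CH}}]\label{thm:CH}
Let $q$ be a nondegenerate indefinite quadratic form over $\QQ$. Let $Z$ be either the group $\Spin(q)$, where $q$ has at least three variables, or an affine quadric $q=b$ with $b\in\QQ^\times$, where $q$ has at least four variables. If $Z^\circ\subset Z$ is open with complement of codimension at least two, then $Z^\circ(\QQ)$ is dense in $Z^\circ(\mathbb A_f)$.
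\end{theorem}

Fix an eligible $n$, put $Q=120|\Delta|n$, and let $S$ be the set of primes dividing $Q$.

\begin{lemma}\label{lem:first}
There is a circle $\Ccal\in\Pcal$ of curvature $b=nc$, where $c\equiv1\pmod Q$ is a positive integer, such that $\prod_{p\mid c}\chi_p(\Ccal)=1$.
\end{lemma}

\begin{proof}
Since $n$ is admissible, data for Lemma \ref{lem:lift} exist. We claim that they can be chosen with
\begin{equation}\label{eq:match}
\sgn(w)\chi(\Ccal_0)=\prod_{p\in S,\ p\text{ odd}}(a_p,n)_p .
\end{equation}
If $\Pcal$ is unsigned, Proposition \ref{prop:signs}(i) lets us change the sign of the left side. If $\Pcal$ is signed, the left side is $\kappa\vartheta(v)$, where $v$ is the end of $w$. When $\theta(n)=0$ we can again change its sign. When $v_p(n)$ is odd for some $p\nmid\Delta^*$, the prime $p$ is odd and $a_p$ may be any unit, so we can change the sign of the right side. In the remaining case \eqref{eq:forced} turns \eqref{eq:match} into $\kappa\theta(n)=r^{v_3(n)}$, which holds because $n$ is eligible.

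Now apply Lemma \ref{lem:lift}. If the approximation is close enough, then $c=b/n$ is an integer congruent to $1$ modulo $Q$, and $b$ differs from the one negative curvature that $\Pcal$ may have. By \eqref{eq:match}, the primes outside $S$ contribute $1$ to $\chi(\Ccal)$.
\end{proof}

The next step passes from this condition on a product to a condition at each prime.

\begin{lemma}\label{lem:second}
The circle $\Ccal$ has a neighbour $\Ccal'$, of curvature $b'\neq0$, such that $c$ is a square in $\ZZ_p^\times$ for every $p\mid b'$, and $v_s(b')=1$ for some prime $s\notin S$.
\end{lemma}

\begin{proof}
Let $f$ be a form of $\Ccal$ and let $\rho$ be a value of $f$ coprime to $c$. Lemma \ref{lem:first} says that the Jacobi symbol $\big(\frac\rho c\big)$ is $1$. Choose a prime $s\notin S$ with $s\equiv\rho\pmod c$. As $c\equiv1\pmod4$, we have $\big(\frac cs\big)=1$. Let $g(z,w)=z^2+zw+\frac{1-c}4w^2$, of discriminant $c$, and consider the quadric
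\begin{equation}\label{eq:quaternary}
f(x,y)-s\,g(z,w)=b .
\end{equation}
We claim that for every $p$ it has a $\ZZ_p$-point at which $(x,y)$ and $(z,w)$ are both primitive, and at which $g(z,w)$ is a unit if $p\mid cs$.

If $p\in S$, then $g$ is equivalent to $zw$ over $\ZZ_p$, so it primitively represents everything and we may take $(x,y)=(1,0)$. If $p\mid c$, take $(z,w)=(1,0)$; then $b+s$ is $\rho$ times a unit square, so it is a value of $f$. For all other $p$ we have $p\geq7$ and $p\nmid\Delta b$. Both forms are then unimodular, so both represent all units, and it suffices to choose a unit $v$ for which $b+sv$ is a unit.

The loci $x=y=0$ and $z=w=0$ have codimension two in \eqref{eq:quaternary}. Theorem \ref{thm:CH} gives an integer solution with $\gcd(x,y)=\gcd(z,w)=1$ and with $g(z,w)$ coprime to $cs$. The corresponding neighbour has curvature $b'=s\,g(z,w)$. An odd prime $p\nmid c$ dividing a primitive value of $g$ has $\big(\frac cp\big)=1$, and $c$ is a square in $\ZZ_2^\times$.
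\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:seed}]
Let $f'$ be a form of $\Ccal'$ with $f'(1,0)=b+b'=nc+b'$. Consider the quadric
\[
q(x,y,j):=f'(x,y)-nj^2=b' .
\]
Let $\Omega_p$ be the set of its $\ZZ_p$-points with $(x,y)$ primitive and $j^2\in1+120\ZZ_p$. We need a rational point lying in every $\Omega_p$, for then $nj^2=f'(x,y)-b'$ is the curvature of a neighbour of $\Ccal'$.

If $p\in S$ or $p\mid b'$, then $(1,0,\sqrt c)\in\Omega_p$. For other $p$, the form $f'$ is unimodular and represents the unit $b'$, so $\Omega_p$ has a point with $j=0$. Since $q$ is indefinite, the Hasse--Minkowski theorem gives a rational point $P$ on the quadric. No rational point has $x=y=0$, because $v_s(b')=1$. Hence every rational point lies in $\Omega_p$ for almost all $p$.

We next adjust $P$ by the classical spinor norm argument; compare \cite{CTX}. Choose $P_p\in\Omega_p$, with $P_s=(1,0,\sqrt c)$ and with $P_p=P$ for almost all $p$. By Witt's theorem $P_p=\sigma_pP$ with $\sigma_p\in\SO(q)(\QQ_p)$, almost always the identity. Let $\nu_p$ be the spinor norm of $\sigma_p$. The plane $P^\perp$ is similar to the norm form of $\QQ(\sqrt m)$, where $m=-\Delta nb'$. So the spinor norms of the stabiliser of $P$ over $\QQ_p$ are the $\nu$ with $(\nu,m)_p=1$.

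We may assume that $\prod_p(\nu_p,m)_p=1$. To see this, note that on the plane $y=0$ the form $q=(nc+b')x^2-nj^2$ is unimodular and hyperbolic over $\ZZ_s$. It has an integral rotation whose spinor norm is a non-square unit; extend this by the identity on the orthogonal complement. It carries $P_s$ to a primitive vector $(x,0,j)$ with $cx^2\equiv j^2\pmod s$. Here $x$ must be a unit, so the new point is still in $\Omega_s$. Since $v_s(m)=1$, composing $\sigma_s$ with this rotation reverses $(\nu_s,m)_s$.

By \cite[Chapter III, Theorem 4]{Serre}, there is now $\nu\in\QQ^\times$ with $(\nu,m)_p=(\nu_p,m)_p$ for all $p$. Every element of $\QQ^\times$ is the spinor norm of a rotation of an indefinite ternary form \cite[101:8]{OMeara}. Take $\sigma\in\SO(q)(\QQ)$ of spinor norm $\nu$, and put $P^*=\sigma P$. If $\sigma_p'$ is a rotation fixing $P$ with spinor norm $\nu\nu_p$, then $\sigma_p\sigma_p'\sigma^{-1}$ has trivial spinor norm and takes $P^*$ to $P_p$. Thus the orbit of $P^*$ under $\Spin(q)(\QQ_p)$ meets $\Omega_p$ for every $p$.

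Let $Z^\circ\subset\Spin(q)$ consist of the $g$ for which $gP^*$ has $(x,y)\ne(0,0)$. Its complement is geometrically a finite union of cosets of the stabiliser of $P^*$, so has codimension two. For almost all $p$, every $g\in Z^\circ(\ZZ_p)$ satisfies $gP^*\in\Omega_p$, and $1\in Z^\circ(\ZZ_p)$. The conditions $g_pP^*\in\Omega_p$ therefore define a nonempty open subset of $Z^\circ(\mathbb A_f)$. By Theorem \ref{thm:CH} it contains a rational $g$, and $gP^*$ is the required point.
\end{proof}

\section{Circles at distance two}\label{sec:two}

In this section $u,j$ are positive integers, and $\Ccal\in\Pcal$ is any circle of curvature $b=uj^2$. Let $\Lambda\subset\OK$ be the lattice spanned by a row of $\Ccal$; it has index $b$. Let $Y$ be a positive multiple of $120\Delta b$, and put
\[
h=|\Delta|Y^2,\qquad\omega=Y\sqrt\Delta,\qquad\omega'=\sqrt{1-h},\qquad\zeta=\omega-\omega' .
\]
Then
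\begin{equation}\label{eq:zeta}
\overline\zeta=-\zeta,\qquad \zeta-\zeta^{-1}=2\omega,\qquad -\zeta^2=2h-1+2\omega\omega' .
\end{equation}
The integer $h-1$ is coprime to $\Delta$ and is $3$ modulo $4$, so $|\Delta|(h-1)$ is not a square. Hence $E=K(\omega')=\QQ(\zeta)$ is a biquadratic field, with real subfield $F=\QQ(\omega\omega')$.

For each prime $p$, define a compact open subset of $E\otimes\QQ_p$ by
\[
\Sigma_p=\begin{cases}
\{\xi+\omega'\beta:\ \xi,\beta\in\Lambda_p\smallsetminus p\Lambda_p\}&p\mid Y,\\
\Ocal_p[\omega']&p\nmid Y,
\end{cases}
\]
where $\Lambda_p=\Lambda\otimes\ZZ_p$. Note that $\Lambda_p=\Ocal_p$ for $p\nmid Y$. Regard $\Sigma=\prod_p\Sigma_p$ as a subset of the ring $\widehat E$ of finite adeles of $E$.

\begin{lemma}\label{lem:norm}
Let $m\in\ZZ$. If some $z\in E\cap\Sigma$ satisfies
\begin{equation}\label{eq:norm}
z\overline z=u(m+j\zeta)(m-j\zeta),
\end{equation}
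then $um^2$ is a curvature of $\Pcal$.
\end{lemma}

\begin{proof}
Write $z=\xi+\omega'\beta$ with $\xi,\beta\in\Lambda$. Then
\[
z\overline z=N(\xi)+(h-1)N(\beta)+[\xi,\beta]\sqrt\Delta\,\omega',
\]
and the right side of \eqref{eq:norm} is $um^2+(2h-1)b+2Yb\sqrt\Delta\,\omega'$. We also have $N(\xi+\omega\beta)=N(\xi)+hN(\beta)+\Delta Y[\xi,\beta]$. So \eqref{eq:norm} is equivalent to the pair of equations
\begin{equation}\label{eq:pair}
[\xi,\beta]=2Yb,\qquad N(\xi+\omega\beta)-N(\beta)+b=um^2 .
\end{equation}
By the first equation, a prime $p$ with $\beta\in p\Lambda$ would divide $2Y$, and hence $Y$. This is excluded by the definition of $\Sigma$. So $\beta$ is the first entry of a row $(\beta,\delta)$ of $\Ccal$, and $\xi=x\beta-2Y\delta$ with $\gcd(x,Y)=1$. The swap $(\beta,\delta')$ belongs to a neighbour of curvature $N(\beta)-b$. Now
\[
\xi+\omega\beta=(x-\epsilon Y)\beta+2Y\delta'
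\]
has coprime coefficients. By \eqref{eq:pair}, that neighbour has a neighbour of curvature $um^2$.
\end{proof}

\begin{lemma}\label{lem:local}
If $um^2\equiv b\pmod{120}$, then \eqref{eq:norm} has a solution $z_p\in\Sigma_p$ for every $p$. For $p\nmid Y$, we may take $z_p$ to be a unit times $m+j\zeta$.
\end{lemma}

\begin{proof}
If $p\nmid Y$, then $p\nmid\Delta u$, so $u=N(\lambda)$ with $\lambda\in\Ocal_p^\times$. Take $z_p=\lambda(m+j\zeta)$.

Let $p\mid Y$. Choose a basis $\beta,\delta$ of $\Lambda_p$ with $[\beta,\delta]=b$ and with $A=N(\beta)$ a unit. Put $\xi=x\beta-2Y\delta$. We need a unit $x$ satisfying the second equation of \eqref{eq:pair}. This is a quadratic equation in $x$, whose coefficients agree modulo $Y$ with those of
\[
A(x^2-1)=um^2-b .
\]
By Hensel's lemma it suffices to find a unit solution of the latter modulo $p$, or modulo $8$ if $p=2$. For $p\le5$ take $x=1$. For $p\geq7$, we may first rescale $\beta$ and $\delta$ by inverse units, so it suffices that every residue be a difference of two nonzero squares. This is clear for $0$. For $v\neq0$, the equation $x_1^2-x_2^2=v$ has $p-1$ solutions modulo $p$, and at most four have $x_1x_2=0$.
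\end{proof}

We now measure the gap between local and global solubility. Choose a positive multiple $\mathfrak m$ of $Y$ such that $\Sigma_p=\Ocal_E\otimes\ZZ_p$ for $p\nmid\mathfrak m$, and such that $\Sigma$ is stable under the group $J$ of units of $\widehat\Ocal_E$ congruent to $1$ modulo $\mathfrak m$. Put
\[
T=\{y\in\widehat E^\times:y\overline y=1\},\qquad G=T/(T\cap E^\times)(T\cap J).
\]
By Hilbert's Theorem 90 for ideles, $y\mapsto\overline y/y$ induces a surjection $\phi$ from the ray class group $\widehat E^\times/E^\times J$ onto $G$. So $G$ is finite, and $G=\Gal(H/E)$ for a class field $H$. Complex conjugation acts on $G$ by inversion and so preserves every subgroup. Therefore \emph{every field between $E$ and $H$ is Galois over $F$}. None of these objects depends on $m$.

\begin{proposition}\label{prop:class}
Suppose that $um^2\equiv b\pmod{120}$ and that $um^2$ is not a curvature of $\Pcal$. Then there is a proper subgroup $G'<G$ such that fewer than $|G|^2$ primes $\mathfrak P\nmid\mathfrak m$ of $E$ satisfy both $\mathfrak P\mid m+j\zeta$ and $\phi(\mathfrak P)\notin G'$.
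\end{proposition}

\begin{proof}
Consider the primes $\mathfrak P\nmid\mathfrak m$ dividing $m+j\zeta$. Let $G'$ be generated by the elements that equal $\phi(\mathfrak P)$ for at least $|G|$ of these primes. It suffices to show that $G'\neq G$. Suppose otherwise. Then every element of $G$ is the product of the $\phi(\mathfrak P)$ over some set of distinct such primes.

Let $\widehat z\in\Sigma$ be the solution of \eqref{eq:norm} given by Lemma \ref{lem:local}. The right side of \eqref{eq:norm} is totally positive, so by Hasse's norm theorem there is also a solution $z_0\in E$. Thus $\widehat z/z_0\in T$. Each of our primes $\mathfrak P$ divides $\widehat z$. If $\pi$ is a product of idelic uniformisers at a set of distinct such primes, then $\widehat z\,\overline\pi/\pi$ is therefore another solution in $\Sigma$. After a suitable change of this kind, $\widehat z/z_0$ is trivial in $G$, say $\widehat z/z_0=y_1y_2$ with $y_1\in T\cap E^\times$ and $y_2\in T\cap J$. Then $z_0y_1=\widehat zy_2^{-1}$ is a solution in $E\cap\Sigma$. By Lemma \ref{lem:norm}, $um^2$ is a curvature, a contradiction.
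\end{proof}

\section{Curvatures in families of powers}\label{sec:powers}

We keep the notation of the last section, and take $m=x^k$. We must check that the primes able to divide $x^k+j\zeta$ are not confined to a proper subgroup of $G$. This is the only step at which $\QQ(i)$ behaves differently from the other fields.

\begin{lemma}\label{lem:kummer}
Let $k\ge1$, with $k$ odd if $K=\QQ(i)$. For infinitely many choices of $Y$, the field $L=\QQ(\alpha)$, where $\alpha^k=-j\zeta$, satisfies $L\cap H=E$.
\end{lemma}

\begin{proof}
The field $L$ contains $\QQ(\zeta)=E$. By \eqref{eq:zeta}, $\alpha$ is a root of
\[
x^{2k}+2j\sqrt\Delta\,Yx^k-j^2 .
\]
As a polynomial in $x$ and $Y$ this is absolutely irreducible, since it is linear in $Y$ with coprime coefficients. Let $K'$ be obtained from $K$ by adjoining the $2k$-th roots of unity. By Hilbert's irreducibility theorem, the polynomial remains irreducible over $K'$ for infinitely many positive integer multiples $Y$ of $120\Delta b$. For these $Y$ we have $[L:E]=k$ and $L\cap K'=K$.

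Suppose that $L\cap H\neq E$. As $H/E$ is abelian, $L\cap H$ contains an extension $M/E$ of prime degree $\ell$, and $\ell\mid k$. The norm of $\alpha$ from $L$ to $M$ is $\alpha^{k/\ell}$ times a $k$-th root of unity. That root of unity lies in $L\cap K'=K$, so $\alpha^{k/\ell}\in M$. The minimal polynomial of $\alpha^{k/\ell}$ over $E$ is $x^\ell+j\zeta$. Since $M/F$ is Galois, $M$ contains all roots of this polynomial and of its conjugate $x^\ell-j\zeta$. Taking ratios, we find a primitive $2\ell$-th root of unity in $L\cap K'=K$. As $K\neq\QQ(\sqrt{-3})$, this forces $K=\QQ(i)$ and $\ell=2$, which is excluded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $d=2k$. It is enough to count the $x$ in one class modulo $120$, and we may assume that the class contains an $x_0\geq1$ with $ux_0^d$ eligible. Proposition \ref{prop:seed}, with $n=ux_0^d$, gives a circle whose curvature has the form $b=uj^2$ and satisfies $b\equiv ux^d\pmod{120}$ for all $x$ in the class.

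Choose distinct $Y_1,\dots,Y_{5R}$ as in Lemma \ref{lem:kummer}, and give the associated objects subscripts $i$. If $ux^d$ is not a curvature, then Proposition \ref{prop:class}, with $m=x^k$, provides proper subgroups $G_i'<G_i$ for all $i$. There are finitely many possible tuples $(G_i')$. We fix one, and call the corresponding $x$ \emph{exceptional}.

The algebraic integers $\alpha_i$ have distinct minimal polynomials over $\QQ$, because $(\alpha_i^k/j-j/\alpha_i^k)^2=4\Delta Y_i^2$. Take $p_0$ so large that primes $p>p_0$ divide neither the discriminant of the product of these polynomials nor any $\mathfrak m_i$. For such $p$, the degree one primes $\mathfrak Q$ of $L_i$ above $p$ correspond bijectively to the roots $\alpha_i\bmod\mathfrak Q$ of the $i$-th polynomial in $\ZZ/p\ZZ$, and different $i$ give different roots. Let $\Rcal(p)\subset\ZZ/p\ZZ$ be the set of these roots, over all $i$, for which
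\[
\phi_i(N_{L_i/E_i}\mathfrak Q)\notin G_i' .
\]
If $x\equiv\alpha_i\pmod{\mathfrak Q}$, then the prime $N_{L_i/E_i}\mathfrak Q$ divides $x^k+j\zeta_i$. So an exceptional $x$ lies in $\Rcal(p)$ for fewer than $W=\sum_i|G_i|^2$ primes $p>p_0$.

By Lemma \ref{lem:kummer}, $\Gal(H_iL_i/L_i)=G_i$, and the Frobenius element of $\mathfrak Q$ is $\phi_i(N_{L_i/E_i}\mathfrak Q)$. At least half of $G_i$ lies outside $G_i'$. Chebotarev's theorem therefore gives
\[
\sum_{p_0<p\le X}\frac{|\Rcal(p)|}p\geq\Big(\frac{5R}2-o(1)\Big)\log\log X .
\]
For large $X$ we can thus divide the primes in $(p_0,X]$ into $2W$ blocks, each contributing at least $(R/W)\log\log X$ to the sum. For each exceptional $x$ there is a union $\Pi$ of $W$ blocks such that $x$ avoids $\Rcal(p)$ for all $p\in\Pi$. The sizes $|\Rcal(p)|$ are bounded by $20kR$. By Brun's upper bound sieve \cite[Theorem 2.2]{HR}, the number of $x\le X$ avoiding these classes is
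\[
\ll X\prod_{p\in\Pi}\Big(1-\frac{|\Rcal(p)|}p\Big)\le\frac X{(\log X)^R}.
\]
The number of choices for $\Pi$ does not depend on $X$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:complete}]
Every positive curvature is eligible, by Theorem \ref{thm:obs}. Conversely, suppose that $n=ux_0^d$ is eligible with $x_0\in I$, and let $q$ be the common difference of $I$. For positive $v\equiv1\pmod{24q}$ we have $x_0v^2\in I$. The integer $u(x_0v^2)^d=nv^{2d}$ has the same residue modulo $24$ and the same squarefree part as $n$, so it is eligible. By Theorem \ref{thm:main}, applied with $n$ and $2d$ in place of $u$ and $d$, it is a curvature for almost all such $v$.

If $\Delta$ is odd, every positive admissible integer is eligible, so there is no reciprocity obstruction. If $\Delta$ is even, Theorem \ref{thm:obs} exhibits one.
\end{proof}

\end{document}
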